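\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,enumerate,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\nn}{{\mathfrak n}}
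\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\kk}{\Bbbk}

\begin{document}

\title[Growth of Artin functions]{On the growth of Artin functions of Noetherian local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Artin function of a system of polynomial equations over a local ring tells how small a perturbation of the equations must be for every solution of the perturbed system to be close to a true solution. It grows at most linearly over a complete discrete valuation ring, and examples with a quadratic lower bound are known in higher dimension. We prove that: (1) over every complete noetherian local ring of dimension at least three, Artin functions can grow faster than any prescribed function; (2) in dimension two and equal characteristic zero, every Artin function is bounded by an iterated exponential; and (3) the uniform bound in Artin's approximation theorem for equations with polynomial coefficients, which is known to be recursive, cannot be chosen primitive recursive.
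\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\mm)$ be a noetherian local ring and $f$ a finite system of polynomials in $R[y_1,\ldots,y_s]$. The \emph{Artin function} of $f$ assigns to $c\in\NN$ the least number $\beta_f(c)\in\NN$ with the following property: every $\bar y\in R^s$ with $f(\bar y)\equiv 0$ modulo $\mm^{\beta_f(c)}$ is congruent modulo $\mm^c$ to a solution of $f=0$. In 1966, Greenberg \cite{Gr66} proved that over an excellent Henselian discrete valuation ring, $\beta_f$ exists and is bounded by a linear function of $c$. By the strong approximation theorem of Artin, Pfister and Popescu \cite{A69,PP75,Po86}, $\beta_f$ exists over every excellent Henselian local ring. This theorem comes with no estimate.

Strong approximation is a statement about perturbations: for sufficiently small $\delta$, the equation $f(y)=\delta$ has no solutions apart from those near solutions of $f(y)=0$. Duc, Nguyen and Quy \cite{DNQ} used it to show that, for suitable factorial local rings, $R/(a+\delta)$ is a domain (resp.\ reduced) for all $\delta\in\mm^N$ as soon as $R/(a)$ is. Their number $N$ is $\beta_f(1)$, where $f=y_1y_2-a$ (resp.\ $f=a-y_1y_2^2$). For perturbations preserving Hilbert functions or Betti numbers, explicit values of $N$ are available through Artin--Rees numbers; see, e.g., \cite{Du22,QT23,Tan26}. To obtain such a theory for nonlinear conditions in general, one would have to answer the following old question, for which we refer to Rond's survey \cite{Ro18}.

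\begin{question}
\label{quest_growth}
How fast can the Artin function of a system over a complete local ring grow? Is it always bounded by a polynomial, by an exponential, or by any function fixed in advance?
\end{question}

The Artin--Rees lemma and Izumi's theorem can both be read as linear bounds for particular Artin functions \cite{Ro06}, and Spivakovsky \cite{Sp90} conjectured that a linear bound always exists. Rond \cite{Ro05} disproved this by an example with a quadratic lower bound. He also obtained doubly exponential upper bounds for special classes of systems in two variables \cite{Ro10,Ro13}. When the coefficients of $f$ are polynomials in $\kk[x_1,\ldots,x_n]$, Artin's proof gives a bound depending only on $n$, $s$, $c$ and the degrees, and this bound is recursive by Lascar \cite{La78} and Becker--Denef--Lipshitz--van den Dries \cite{BDLD79}. To our knowledge, no Artin function was known to grow faster than every polynomial.

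We answer Question \ref{quest_growth}. Put $F_1(c)=2c$, and let $F_{j+1}(c)$ be the result of applying $F_j$ to the number $1$ exactly $c$ times. Thus $F_2(c)=2^c$, while $F_3(c)$ is a tower of $c$ twos.

\begin{maintheorem}
Let $R$ be a complete noetherian local ring and $\kk$ a field.
\begin{enumerate}[\quad \rm (1)]
\item If $\dim R\ge 3$, then for every function $\gamma\colon\NN\to\NN$ there is a system $f$ over $R$ with $\beta_f(c)>\gamma(c)$ for all $c\gg0$ \textup{(}Theorem \ref{thm_arbitrary}\textup{)}.
\item If $\dim R\le 2$ and $R$ contains $\QQ$, then every Artin function over $R$ is bounded by a finite iterate of $c\mapsto 2^c$ \textup{(}Theorem \ref{thm_dimtwo}\textup{)}.
\item For every $j\ge2$ there is a system $f$ with coefficients in $\ZZ[x_1,\ldots,x_{2j+1}]$ whose Artin function over $\kk[\![x_1,\ldots,x_{2j+1}]\!]$ satisfies $\beta_f(c)>F_j(c)$ for all $c\gg0$. In particular, Artin's uniform bound cannot be chosen primitive recursive \textup{(}Theorem \ref{thm_ackermann} and Corollary \ref{cor_notPR}\textup{)}.
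\end{enumerate}
\end{maintheorem}

By (1) and (2), for a complete local ring $R$ containing $\QQ$, some function eventually dominates all Artin functions over $R$ if and only if $\dim R\le2$. The growth in (3) also occurs for the order $N$ of a perturbation needed to keep an unsolvable equation unsolvable (Corollary \ref{cor_perturb}).

Parts (1) and (3) rest on one construction. With two extra variables, a single finite system can express that two points are joined by a chain of \emph{unspecified length}. For power series rings the statement reads as follows.

\begin{theorem}[see Theorem \ref{thm_chain} and Lemma \ref{lem_Fermat}]
Let $A=\kk[\![x_1,\ldots,x_n]\!]$ with $n\ge1$, and let $P(a,b)$ be a system of degree at most $2$ over $A$ in two $r$-tuples of unknowns. There is a system $P^*(a,b,\xi,\eta,w)$ over $A[\![u,v]\!]$ with the following properties.
\begin{enumerate}[\quad \rm (i)]
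\item Let $a^{(0)},\ldots,a^{(L)}\in A^r$ satisfy $P(a^{(i)},a^{(i+1)})=0$ for all $i<L$, where $L\ge2$ is even. Then for each $e\ge 3\cdot10^L$, $P^*$ has a solution with $(a,b,\xi,\eta)=(a^{(0)},a^{(L)},u^e,v^e)$.
\item For every solution of $P^*$ with $v\nmid\xi$ and $u\nmid\eta$, the images of $a$ and $b$ in $A^r$ are equivalent under the equivalence relation generated by $P=0$.
\end{enumerate}
\end{theorem}

The chain is stored at the vertices of a Newton polygon. The model for this is the classical theta series of the Tate curve, which wrap a long chain of lines around a fixed polygon.

Section \ref{sect_background} collects the facts that we need on approximation, monomial valuations and Fermat curves. Section \ref{sect_growth} contains the proofs of the main results and a question left open in dimension two.

\section{Background}
\label{sect_background}

A \emph{system} over $R$ is a finite tuple of polynomials with coefficients in $R$, and its solutions are taken in $R$. Membership in an ideal and congruences are understood entrywise for tuples. For an ideal $\fa\subseteq R[y_1,\ldots,y_s]$ and $p\in R^s$, we write $\fa(p)=\{G(p)\mid G\in\fa\}$. The function $\beta_f$ is nondecreasing and depends only on the ideal $\fa=(f)$, so we also denote it by $\beta_\fa$.

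\begin{theorem}[Strong approximation]
\label{thm_SAP}
\leavevmode
\begin{enumerate}[\quad \rm (i)]
\item \textup{(\cite{PP75,Po86})} Over an excellent Henselian local ring $R$, every system has an Artin function, and every solution in $\widehat R$ is an $\mm$-adic limit of solutions in $R$.
\item \textup{(\cite[Theorem 6.1]{A69}, \cite{La78,BDLD79})} There is a recursive function $\beta\colon\NN^4\to\NN$ with the following property. Let $\kk$ be a field and $f$ a system in $\kk[x_1,\ldots,x_n,y_1,\ldots,y_s]$ whose degrees sum to at most $d$. Then the Artin function of $f$ over $\kk[\![x_1,\ldots,x_n]\!]$ satisfies $\beta_f(c)\le\beta(n,s,d,c)$.
\end{enumerate}
\end{theorem}

\begin{rem}
\label{rem_lower}
All our lower bounds are obtained as follows. If $f(\bar y)\in\mm^b$ and no solution of $f$ is congruent to $\bar y$ modulo $\mm^c$, then $\beta_f(c)>b$.
\end{rem}

The next lemma on change of rings is standard.

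\begin{lemma}
\label{lem_change}
\leavevmode
\begin{enumerate}[\quad \rm (i)]
\item A system over an excellent Henselian local ring $R$ has the same Artin function over $R$ and over $\widehat R$.
\item Let $(S,\nn)\to(R,\mm)$ be a finite local homomorphism of complete noetherian local rings, and suppose $\mm^\kappa\subseteq\nn R$. For every system $f$ over $R$ there is a system $f'$ over $S$ with $\beta_f\le\kappa\beta_{f'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the density of $R$ in $\widehat R$ and Theorem \ref{thm_SAP}(i).

For (ii), choose generators $\epsilon_1,\ldots,\epsilon_q$ of the $S$-module $R$, with presentation matrix $M$. Substituting $y_i=\sum_jy_{ij}\epsilon_j$, write each member of $f$ as $f_l=\sum_jf_{lj}\epsilon_j$, where the $f_{lj}$ are polynomials over $S$. Let $f'$ consist of the entries of the vectors $(f_{lj})_j-Mw_l$, where the $w_l$ are new tuples of unknowns. A solution of $f$ modulo $\mm^{\kappa b}\subseteq\nn^bR$ lifts to a solution of $f'$ modulo $\nn^b$, and a solution of $f'$ maps to a solution of $f$.
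\end{proof}

Let $\fb=(G_1,\ldots,G_q)\subseteq R[y_1,\ldots,y_s]$. For $E\subseteq\{1,\ldots,q\}$, let $\Delta_E$ be the ideal of $|E|\times|E|$ minors of the matrix $(\partial G_i/\partial y_j)_{i\in E,\,j\le s}$. The \emph{Elkik ideal} of $G_1,\ldots,G_q$ is
\begin{equation}
\label{eq_Elkik}
H=\sum_E\Delta_E\cdot\bigl((G_i\mid i\in E):\fb\bigr).
\end{equation}
We use Newton's method in the following form.

\begin{lemma}[Elkik {\cite[Lemme 1]{El73}}]
\label{lem_Elkik}
Let $(R,\mm)$ be a complete noetherian local ring, $\tau\in\mm$ a non-zerodivisor, and $p\in R^s$. If $\tau\in H(p)$ and $\fb(p)\subseteq(\tau^3)$, then $\fb$ has a zero congruent to $p$ modulo $\tau^2$.
\end{lemma}

Next we recall monomial valuations. Let $S$ be a two-dimensional regular local ring with regular system of parameters $u,v$ and residue field $K$. For a real number $\rho>0$, give $u^iv^j$ the weight $i\rho+j$, and filter $S$ by the ideals generated by the monomials of weight at least a given number. A monomial ideal in $u,v$ has the same colength as its counterpart in $K[U,V]$. Hence the associated graded ring is $K[U,V]$, and the order function $\nu_\rho$ of the filtration is a valuation. For $0\ne w\in S$ we have
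\begin{equation}
\label{eq_limits}
\lim_{\rho\to\infty}\nu_\rho(w)/\rho=\ord_u(w),\qquad \lim_{\rho\to0}\nu_\rho(w)=\ord_v(w),
\end{equation}
where $\ord_u$ and $\ord_v$ are the $u$-adic and $v$-adic valuations. For a nonzero vector $z$ over $S$, let $\nu_\rho(z)$ be the least value of $\nu_\rho$ on its entries. The \emph{initial vector} $z_\rho$ is the nonzero vector over $K[U,V]$ formed by the classes of the entries in weight $\nu_\rho(z)$.

\begin{lemma}
\label{lem_initial}
For $\rho'$ sufficiently close to $\rho$, the vector $z_{\rho'}$ is the sum of the terms of least $\rho'$-weight in $z_\rho$.
\end{lemma}

\begin{proof}
Write $z=\sum c_{ij}u^iv^j+z'$. Here the sum runs over the monomials occurring in $z_\rho$, and $z'$ is a combination of finitely many monomials of $\rho$-weight greater than $\nu_\rho(z)$. For $\rho'$ near $\rho$, the latter monomials still have larger weight than all the former.
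\end{proof}

For a field $K$, an element $t\in K$ and an integer $\ell\ge3$, put
\begin{equation}
\label{eq_K0}
K_0=\{\alpha\in K\mid 1+t\alpha^\ell \text{ is an $\ell$-th power in } K\}.
\end{equation}
The idea of using such equations to detect constants and integral elements comes from the model theory of fields. It goes back to J.~Robinson; see \cite{JL89} for power series in several variables. We include a proof of what we need.

\begin{lemma}
\label{lem_Fermat}
Assume that $\ell$ is invertible in $K$ and that $t$ is not an $\ell$-th power in $K$.
\begin{enumerate}[\quad \rm (i)]
\item Let $g=(g_0,g_1,\ldots,g_r,g_1',\ldots,g_r')$ be a nonzero vector over $K[U,V]$ such that $(g_j')^\ell=g_0^\ell+tg_j^\ell$ for $1\le j\le r$. Then $g_0\ne0$ and $g=g_0\cdot(1,\alpha,\omega)$ for some $\alpha\in K_0^r$ and $\omega\in K^r$.
\item If $K$ is the fraction field of $A=\kk[\![x_1,\ldots,x_n]\!]$ and $t=x_1$, then $K_0=A$.
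\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $g_0=0$, comparing leading coefficients in $(g_j')^\ell=tg_j^\ell$ gives $g_j=g_j'=0$ for all $j$, a contradiction. So $(g_j/g_0,g_j'/g_0)$ defines a rational map from the plane to a smooth projective plane curve of degree $\ell\ge3$. This curve has positive genus, so the map is constant by L\"uroth's theorem.

(ii) Hensel's lemma gives $A\subseteq K_0$. Let $B=\overline\kk[\![\tau,x_2,\ldots,x_n]\!]$ with $\tau^\ell=x_1$. This ring is factorial and faithfully flat over $A$, and its units are $\ell$-th powers.

The equation $X^\ell+Y^\ell=Z^\ell$ has no solution in pairwise coprime non-units of $B$. Indeed, given one, the $\ell$ factors $Z-\zeta Y$ of $X^\ell$, where $\zeta^\ell=1$, are pairwise coprime non-units, hence $\ell$-th powers. Three of them satisfy a linear relation with coefficients in $\overline\kk^\times$. This yields a new solution of the same kind, in which the least order of an entry has been divided by $\ell$. Such a descent cannot go on forever.

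Now let $\omega^\ell=1+x_1\alpha^\ell$ with $\alpha,\omega\in K$ and $\alpha\ne0$. Write $\tau\alpha=X/Y$ in lowest terms and put $Z=\omega Y$. Then $Z^\ell=X^\ell+Y^\ell$, so $Z\in B$ and $X,Y,Z$ are pairwise coprime. If $Y$ is not a unit, then one of $X,Z$ is a unit, hence both are. But $Z/X=\omega/(\tau\alpha)$ cannot be a unit, because $\ord_\tau(K^\times)=\ell\ZZ$. So $Y$ is a unit and $\tau\alpha\in B$. As $\ell$ divides $\ord_\tau(\alpha)$, we get $\alpha\in B\cap K=A$.
\end{proof}

Finally, write $G^{\circ L}$ for the $L$-th iterate of a function $G$, so that $F_{j+1}(e)=F_j^{\circ e}(1)$. Each $F_j$ is increasing and satisfies $F_j(e)\ge e$. By a classical theorem of Ackermann and P\'eter (see \cite{Rose}), for each primitive recursive function $\phi\colon\NN^r\to\NN$ there is a $j$ such that
\begin{equation}
\label{eq_PR}
\phi(e_1,\ldots,e_r)\le F_j(\max_i e_i)\quad\text{whenever } \max_i e_i\gg0.
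\end{equation}

\section{Lower and upper bounds for Artin functions}
\label{sect_growth}

We begin with the absence of any bound in dimension at least three. No assumption is made on the characteristic or on the singularities of the ring.

\begin{theorem}
\label{thm_arbitrary}
Let $(R,\mm)$ be a complete noetherian local ring with $\dim R\ge3$, and let $\gamma\colon\NN\to\NN$ be any function. Then there is a system $f$ over $R$ such that $\beta_f(c)>\gamma(c)$ for all $c\gg0$.
\end{theorem}

The proof is given after Theorem \ref{thm_chain}, which is its main ingredient. That theorem holds in the following situation.

\begin{setup}
\label{setup}
Let $(R,\mm)$ be a Henselian noetherian local ring and $\pp$ a prime ideal such that $R_\pp$ is regular of dimension two. Let $u,v\in\pp$ generate $\pp R_\pp$. Let $K$ be the residue field of $R_\pp$, and denote images in $K$ by a bar. Fix $t\in\mm\setminus\pp$ and an integer $\ell\ge3$, invertible in $R$, such that $\bar t$ is not an $\ell$-th power in $K$. Define $K_0$ by \eqref{eq_K0}, and put $\lambda=\max\{\ell,8\}+2$.
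\end{setup}

For example, one may take $R=\kk[\![x_1,\ldots,x_n,u,v]\!]$, $\pp=(u,v)$, $t=x_1$ and $\ell\in\{3,5\}$ different from $\operatorname{char}\kk$. Then $\lambda=10$, and $K_0=\kk[\![x_1,\ldots,x_n]\!]$ by Lemma \ref{lem_Fermat}(ii).

\begin{theorem}
\label{thm_chain}
In Setup \ref{setup}, let $P(a,b)$ be a system over $R$ of degree at most $2$ in unknowns $a=(a_1,\ldots,a_r)$ and $b=(b_1,\ldots,b_r)$. Let $\sim$ be the equivalence relation on $K_0^r$ generated by the pairs $(\alpha,\alpha')$ with $\bar P(\alpha,\alpha')=0$. Then there is a system $P^*(a,b,\xi,\eta,w)$, where $w$ is a tuple of auxiliary unknowns, such that:
\begin{enumerate}[\quad \rm (i)]
\item if $L\ge2$ is even, $a^{(0)},\ldots,a^{(L)}\in R^r$ satisfy $P(a^{(i)},a^{(i+1)})=0$ for $0\le i<L$, and $e\ge3\lambda^L$, then $P^*$ has a solution with $(a,b,\xi,\eta)=(a^{(0)},a^{(L)},u^e,v^e)$;
\item every solution of $P^*$ with $\xi\notin vR_\pp$ and $\eta\notin uR_\pp$ satisfies $\bar a\sim\bar b$.
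\end{enumerate}
The coefficients of $P^*$ lie in the subring generated by $t,u,v$ and the coefficients of $P$.
\end{theorem}

\begin{proof}
Introduce two blocks of unknowns
\[
g=(g_0,g_1,\ldots,g_r,g_1',\ldots,g_r'),\qquad h=(h_0,h_1,\ldots,h_r,h_1',\ldots,h_r').
\]
Let $\mathcal F$ be the set consisting of the forms of degree $\ell$
\begin{equation}
\label{eq_F1}
(g_j')^\ell-g_0^\ell-tg_j^\ell,\qquad (h_j')^\ell-h_0^\ell-th_j^\ell\qquad(1\le j\le r)
\end{equation}
and the forms of degree $8$
\begin{equation}
\label{eq_F2}
g_0^4h_0^4\;Q\Bigl(\frac{g_1}{g_0},\ldots,\frac{g_r}{g_0},\frac{h_1}{h_0},\ldots,\frac{h_r}{h_0}\Bigr),
\end{equation}
where $Q(a,b)$ runs over the products $P_i(a,b)P_j(b,a)$ for all members $P_i,P_j$ of $P$. Write $I$ for the ideal $(g_0,h_0)$. The system $P^*$ expresses the conditions
\begin{align}
F(g,h)&\in uvI^{\deg F} &&(F\in\mathcal F),\label{eq_C1}\\
\xi\eta&\in I,\label{eq_C2}\\
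\eta h_0,\ \ \eta(g_j-a_jg_0)&\in uI &&(1\le j\le r),\label{eq_C3}\\
\xi h_0,\ \ \xi(g_j-b_jg_0)&\in vI &&(1\le j\le r).\label{eq_C4}
\end{align}
Each of them becomes one polynomial equation once unknown coefficients are introduced. For instance, \eqref{eq_C1} reads $F=uv\sum_{i=0}^dq_ig_0^ih_0^{d-i}$ with $d=\deg F$. The tuple $w$ consists of $g$, $h$ and these coefficients.

\medskip
For (i): Put
\[
m_i=u^{\lambda^i}v^{\lambda^{L-i}}\quad(0\le i\le L),\qquad J=(m_0,\ldots,m_L)\subseteq(uv).
\]
If $j\ge i+2$, then $m_im_j$ is divisible by $m_{i+1}^\lambda=u^{\lambda^{i+2}}v^{\lambda^{L-i}}$. Thus
\begin{equation}
\label{eq_far}
m_im_j\in J^\lambda\quad\text{whenever } |i-j|\ge2.
\end{equation}
By Hensel's lemma there are $\omega^{(i)}\in R^r$ with $(\omega^{(i)}_j)^\ell=1+t(a^{(i)}_j)^\ell$ for all $j$. Let $p_i\in R^{4r+2}$ be the vector that has $(1,a^{(i)},\omega^{(i)})$ in the block $g$ if $i$ is even, in the block $h$ if $i$ is odd, and zero in the other block. Define
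\[
(g,h)=\sum_{i=0}^Lm_ip_i,\qquad\text{so that}\qquad g_0=\sum_{i\text{ even}}m_i,\quad h_0=\sum_{i\text{ odd}}m_i.
\]

\textbf{Claim:} $J^3=IJ^2$.

By \eqref{eq_far}, $m_i^2$ is congruent modulo $J^\lambda$ to $m_ig_0$ or to $m_ih_0$. In a product $m_im_jm_k$, either an index is repeated or two indices differ by at least $2$. Hence $J^3\subseteq IJ^2+J^{\lambda+1}$. Since $I\subseteq J\subseteq\mm$, the claim follows from Nakayama's lemma.

Consequently $J^3\subseteq I$, and $J^{d+2}=I^dJ^2\subseteq uvI^d$ for all $d$.

Let $F\in\mathcal F$ have degree $d$, and consider the polynomial $F(\sum_iT_ip_i)\in R[T_0,\ldots,T_L]$. It vanishes identically when all variables but two consecutive ones are set to zero. For \eqref{eq_F1} this holds by the choice of $\omega^{(i)}$. For \eqref{eq_F2} it holds because $Q(a^{(i)},a^{(i+1)})=Q(a^{(i+1)},a^{(i)})=0$. So each monomial of this polynomial involves two variables $T_i,T_j$ with $|i-j|\ge2$. By \eqref{eq_far},
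\[
F(g,h)\in J^\lambda\subseteq J^{d+2}\subseteq uvI^d,
\]
which is \eqref{eq_C1}.

Next, $u^ev^e$ is divisible by $m_0^3=u^3v^{3\lambda^L}\in I$, which gives \eqref{eq_C2}. The elements $h_0$ and $g_j-a_j^{(0)}g_0$ belong to $(m_1,\ldots,m_L)\subseteq(u^4)$. After multiplication by $v^e$ they belong to $(um_0^3)\subseteq uI$. This proves \eqref{eq_C3}. Since $L$ is even, the same argument with $m_L$ in place of $m_0$ proves \eqref{eq_C4}.

\medskip
For (ii): We work in the regular local ring $R_\pp$. There $\xi\eta\ne0$, so $IR_\pp\ne0$ by \eqref{eq_C2}, and the vector $z=(g,h)$ is nonzero. For $\rho>0$, split its initial vector into two blocks, $z_\rho=(G_\rho,H_\rho)$; one of them may be zero. For $F\in\mathcal F$ of degree $d$, condition \eqref{eq_C1} gives $\nu_\rho(F(z))>d\,\nu_\rho(z)$. Therefore $\bar F(z_\rho)=0$ in $K[U,V]$.

By \eqref{eq_F1} and Lemma \ref{lem_Fermat}(i), each nonzero block of $z_\rho$ is a polynomial multiple of a constant vector $(1,\alpha,\omega)$ with $\alpha\in K_0^r$. Let $T_\rho\subseteq K_0^r$ be the set of points $\alpha$ obtained in this way; it has one or two elements. Suppose that both blocks are nonzero, with points $\alpha$ and $\alpha'$. Then \eqref{eq_F2} gives $\bar P_i(\alpha,\alpha')\bar P_j(\alpha',\alpha)=0$ for all $i,j$. So $\bar P(\alpha,\alpha')=0$ or $\bar P(\alpha',\alpha)=0$. In every case, $T_\rho$ lies in a single equivalence class.

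By Lemma \ref{lem_initial}, $T_{\rho'}\subseteq T_\rho$ for all $\rho'$ near $\rho$. So the class containing $T_\rho$ is a locally constant function of $\rho\in(0,\infty)$, and hence it is constant.

It remains to find $\bar a$ and $\bar b$ in this class. Since $\ord_u(\eta)=0$, condition \eqref{eq_C3} shows that $h_0$ and all $g_j-a_jg_0$ have $u$-adic order greater than $\ord_u(I)$. In particular $\ord_u(I)=\ord_u(g_0)$. By \eqref{eq_limits}, for $\rho\gg0$ we have
\[
\nu_\rho(h_0)>\nu_\rho(g_0),\qquad \nu_\rho(g_j-a_jg_0)>\nu_\rho(g_0)\quad(1\le j\le r).
\]
The first inequality shows that the entry of $H_\rho$ corresponding to $h_0$ vanishes, so $H_\rho=0$ by Lemma \ref{lem_Fermat}(i). Hence $G_\rho\ne0$, and the same lemma gives $\nu_\rho(g_0)=\nu_\rho(z)$. The other inequalities now give $T_\rho=\{\bar a\}$. Likewise, \eqref{eq_C4} gives $T_\rho=\{\bar b\}$ for $\rho$ close to $0$. Thus $\bar a\sim\bar b$.
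\end{proof}

We apply this to the two steps of Horner's scheme for polynomials with coefficients $0$ and $1$. We then ask the chain to end at a series of Liouville type.

\begin{proof}[Proof of Theorem \ref{thm_arbitrary}]
We may assume that $\gamma$ is nondecreasing. By Lemma \ref{lem_change}(ii), applied to a surjection with $\kappa=1$, we may replace $R$ by a quotient. So assume that $R$ is a domain of dimension three.

We first place ourselves in Setup \ref{setup}. The regular locus of $R$ is open, so $R[1/t]$ is regular for some $0\ne t\in\mm$. Extend $t$ to a system of parameters $t,t_2,t_3$, and choose a prime $\pp\supseteq(t_2,t_3)$ with $\dim R/\pp=1$. Then $t\notin\pp$, and $R_\pp$ is regular of dimension two. The normalization of $R/\pp$ is a discrete valuation ring in which $\bar t$ has positive value. Let $\ell\ge3$ be a prime number that does not divide this value and differs from the characteristic of $R/\mm$.

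Take $r=1$ and
\[
P(a,b)=(b-ta)(b-ta-1).
\]
Every element $\sum_{i<L}\varepsilon_it^i$ with $\varepsilon_i\in\{0,1\}$ is reached from $0$ by a chain of $L$ steps as in Theorem \ref{thm_chain}(i). On the other hand, the equivalence class of $0$ is contained in the countable subring $\Lambda\subseteq K$ generated by $\bar t$ and $\bar t^{-1}$.

For even $L\ge2$ put $e(L)=3\lambda^L$. By Krull's intersection theorem there is an integer $c(L)$ such that
\begin{equation}
\label{eq_cL}
u^{e(L)}\notin(vR_\pp\cap R)+\mm^{c(L)},\qquad v^{e(L)}\notin(uR_\pp\cap R)+\mm^{c(L)}.
\end{equation}
We take $c(L)$ strictly increasing in $L$. Choose even integers $2\le L_1<L_2<\cdots$ with $L_{i+1}>\gamma(c(L_i))$ for all $i$, and put
\[
\alpha_0=\sum_{i\text{ even}}\varepsilon_it^{L_i-1},\qquad\alpha_1=\sum_{i\text{ odd}}\varepsilon_it^{L_i-1},\qquad\varepsilon_i\in\{0,1\}.
\]
Two different series in $t$ with coefficients $0$ and $1$ differ by a unit times a power of $t$, so they have different images in $K$. As $\Lambda$ is countable, we can choose the $\varepsilon_i$ so that $\bar\alpha_0,\bar\alpha_1\notin\Lambda$.

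Let $f$ be the system
\[
P^*(0,b,\xi,\eta,w)=0,\qquad(b-\alpha_0)(b-\alpha_1)=0.
\]
By Theorem \ref{thm_chain}(ii), each solution of $f$ has $\xi\in vR_\pp$ or $\eta\in uR_\pp$.

Fix $i\ge1$. Let $b$ be the sum of the terms $\varepsilon_jt^{L_j-1}$ with $j\le i$ and $j\equiv i\pmod 2$. By Theorem \ref{thm_chain}(i), the first group of equations has a solution with this $b$ and with $\xi=u^{e(L_i)}$, $\eta=v^{e(L_i)}$. It satisfies the last equation modulo $t^{L_{i+2}-1}$. By \eqref{eq_cL}, it is not congruent modulo $\mm^{c(L_i)}$ to any solution of $f$. Remark \ref{rem_lower} gives $\beta_f(c(L_i))\ge L_{i+2}$. So for $c(L_i)\le c\le c(L_{i+1})$,
\[
\beta_f(c)\ge L_{i+2}>\gamma(c(L_{i+1}))\ge\gamma(c).
\]
These intervals cover all $c\ge c(L_1)$.
\end{proof}

\begin{rem}
(1) Over $\kk[\![t,u,v]\!]$, the system $f$ is a fixed system with coefficients in $\ZZ[t,u,v]$ together with one quadratic equation. Only the two series $\alpha_0,\alpha_1$ in $t$ depend on $\gamma$. For $\kk=\mathbb C$ they converge, so by Lemma \ref{lem_change}(i) the theorem also holds for the ring $\mathbb C\{t,u,v\}$ of convergent power series.

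(2) Over $\kk[\![x_1,\ldots,x_n]\!]$, replacing two equations $f_1,f_2$ by $f_1^2+x_1f_2^2$ keeps the set of solutions and does not decrease the Artin function. So over these rings our lower bounds hold for a single equation.
\end{rem}

By Theorem \ref{thm_SAP}(ii), arbitrary growth is impossible when the coefficients are polynomials. Our second main result shows how much growth remains.

\begin{theorem}
\label{thm_ackermann}
Let $\kk$ be a field, $j\ge2$ and $n\ge2j+1$. There is a system $f$ with coefficients in $\ZZ[x_1,\ldots,x_n]$ whose Artin function over $\kk[\![x_1,\ldots,x_n]\!]$ satisfies $\beta_f(c)>F_j(c)$ for all $c\gg0$.
\end{theorem}

For the proof we feed Theorem \ref{thm_chain} with its own output. Write $A_n=\kk[\![x_1,\ldots,x_n]\!]$ and $x^e=(x_1^e,\ldots,x_n^e)$.

\begin{definition}
A tuple $\sigma\in A_n^n$ is \emph{axial} if $\sigma_i\notin(x_j\mid j\ne i)$ for every $i$. A function $G\colon\NN\to\NN$ is \emph{$n$-realizable} if there is a system $\Sigma(\sigma,\sigma',w)$ with coefficients in $\ZZ[x_1,\ldots,x_n]$, where $\sigma$ and $\sigma'$ are $n$-tuples of unknowns, such that:
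\begin{enumerate}[\quad \rm (a)]
\item for every solution of $\Sigma$ in $A_n$, if $\sigma$ is axial then so is $\sigma'$;
\item for every $e\gg0$, there is a solution with $\sigma=x^e$ and $\sigma'=x^{e'}$ for some $e'\ge G(e)$.
\end{enumerate}
\end{definition}

Clearly, a function that is eventually bounded by an $n$-realizable function is $n$-realizable. For $e\ge3$, let $L(e)$ be the largest even integer $L$ with $3\cdot10^L\le e$, and put $L(e)=0$ for $e<3$. Thus $10^{L(e)}>e/300$.

\begin{lemma}
\label{lem_realize}
Let $G$ and $G'$ be nondecreasing, unbounded, $n$-realizable functions.
\begin{enumerate}[\quad \rm (i)]
\item $G'\circ G$ is $n$-realizable.
\item $G$ is $(n+1)$-realizable.
\item If $G(e)\ge e$ for all $e$, then $G^*(e):=G^{\circ L(e)}(2)$ is $(n+2)$-realizable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use the output of the system for $G$ as the input of the system for $G'$.

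For the other parts we use the following observation. To realize a function in $m$ variables, it suffices to produce the first coordinate of the output. That is, we need a system in which $\sigma_1'\notin(x_2,\ldots,x_m)$ whenever $\sigma$ is axial, and which for $e\gg0$ has a solution with $\sigma=x^e$ and $\sigma_1'=x_1^{e'}$, with $e'$ as in (b). The other coordinates are then supplied, with the same $e'$, by copies of this system in which the $x_i$ and the $\sigma_i$ are permuted cyclically.

For (ii): Regard a system realizing $G$ as a system over $A_{n+1}$. Reducing solutions modulo $x_{n+1}$ shows that it produces the first coordinate.

For (iii): Let $\Sigma$ realize $G$, with (b) valid for all $e\ge e_0$, where $e_0\ge2$. Add the equations $\sigma_i'=\sigma_iw_i''$ with new unknowns $w_i''$. Since $G(e)\ge e$, property (b) is preserved. Now for every solution,
\begin{equation}
\label{eq_twoway}
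\sigma\text{ is axial}\iff\sigma'\text{ is axial}.
\end{equation}
By introducing further unknowns for products, we may also assume that $\Sigma$ has degree at most $2$ in the unknowns. Define
\[
P\bigl((\sigma,w),(\sigma',w')\bigr)=\Sigma(\sigma,\sigma',w).
\]
Apply Theorem \ref{thm_chain} to $R=A_{n+2}$, with $u=x_{n+1}$, $v=x_{n+2}$, $t=x_1$ and $\lambda=10$. By Lemma \ref{lem_Fermat}(ii), $K_0=A_n$. So by \eqref{eq_twoway}, the property that the first $n$ coordinates form an axial tuple is constant on each equivalence class.

Let $\theta$ be the input $(n+2)$-tuple. Consider the system
\[
P^*(a,b,\theta_{n+1},\theta_{n+2},w^*)=0,\qquad a_i=x_i^{e_0}\quad(1\le i\le n),
\]
with output $b_1$. Suppose that $\theta$ is axial. Then $\theta_{n+1}\notin(v)$ and $\theta_{n+2}\notin(u)$, so $\bar a\sim\bar b$. Hence $(\bar b_1,\ldots,\bar b_n)$ is axial in $A_n$, and $b_1\notin(x_2,\ldots,x_{n+2})$.

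Suppose now that $\theta=x^e$ with $e\ge300$, and let $L=L(e)\ge2$. Applying (b) $L$ times, we get a chain $a^{(i)}=(x_1^{e_i},\ldots,x_n^{e_i},w^{(i)})$, $0\le i\le L$, with $e_{i+1}\ge G(e_i)$. By Theorem \ref{thm_chain}(i), our system has a solution with $b_1=x_1^{e_L}$. Since $e_L\ge G^{\circ L}(2)$, we are done.
\end{proof}

\begin{lemma}
\label{lem_Fj}
For $j\ge2$ and $n\ge2j+1$, the function $F_j$ is $n$-realizable.
\end{lemma}

\begin{proof}
For any $D\ge1$ and any $n$, the equations $\sigma_i'=\sigma_i^D$ realize $e\mapsto De$. Take $n=1$ and $G(e)=1000e$. Then $G^*(e)\ge(e/300)^3$, so $e\mapsto e^2$ is $3$-realizable by Lemma \ref{lem_realize}(iii). By composition, so is $G(e)=e^{1024}$. For this function,
\[
G^*(e)=2^{1024^{L(e)}}\ge2^e\quad\text{for } e\gg0.
\]
Thus $F_2$ is $5$-realizable.

Assume that $F_j$ is $(2j+1)$-realizable for some $j\ge2$. By Lemma \ref{lem_realize}, $F_j^*\circ F_2\circ F_2$ is $(2j+3)$-realizable. We have $F_j^*(e)\ge F_{j+1}(L(e))$, and $L(2^{2^e})\ge e$ for $e\gg0$. Hence $F_{j+1}$ is $(2j+3)$-realizable. Larger values of $n$ are covered by Lemma \ref{lem_realize}(ii).
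\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ackermann}]
By Lemmas \ref{lem_Fj} and \ref{lem_realize}(i), some system $\Sigma$ realizes $e\mapsto F_j(2e)$ in $n$ variables. Let $f$ consist of $\Sigma$ and the equation $\sigma_1'=0$. By (a), no solution of $f$ has $\sigma$ axial. By (b), for $c\gg0$ there is a solution of $f$ modulo $\mm^{F_j(2c-2)}$ with $\sigma=x^{c-1}$. Every tuple congruent to $x^{c-1}$ modulo $\mm^c$ is axial. So Remark \ref{rem_lower} gives $\beta_f(c)>F_j(2c-2)\ge F_j(c)$.
\end{proof}

\begin{corollary}
\label{cor_notPR}
No function $\beta$ as in Theorem \ref{thm_SAP}\textup{(ii)} is primitive recursive, even if the field $\kk$ is fixed.
\end{corollary}

\begin{proof}
Otherwise, by \eqref{eq_PR}, there is a single $j\ge2$ such that for all fixed $n,s,d$ we have $\beta(n,s,d,c)\le F_j(c)$ for $c\gg0$. This contradicts Theorem \ref{thm_ackermann}.
\end{proof}

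The stability results of \cite{DNQ} quoted in the introduction have the following shape: if $a$ is not a value of a polynomial map $\Phi$, then neither is $a+\delta$ for $\delta\in\mm^N$. For a general $\Phi$, the least such $N$ can be very large even for the simplest right-hand sides. We make no such claim about the two particular maps used in \cite{DNQ}.

\begin{corollary}
\label{cor_perturb}
Let $j\ge2$ and $n\ge2j+1$. There is a polynomial map $\Phi\colon A_n^s\to A_n^q$ with coefficients in $\ZZ[x_1,\ldots,x_n]$ and the following property. For each $e\gg0$, the vector $a=(x_1^e,\ldots,x_n^e,0,\ldots,0)$ is not a value of $\Phi$, but $a+\delta$ is a value of $\Phi$ for some $\delta\in\mm^{F_j(e)}$.
\end{corollary}

\begin{proof}
Let $\Sigma$ realize $F_j$, and put $\Phi(\sigma,\sigma',w)=(\sigma,\sigma_1',\Sigma(\sigma,\sigma',w))$.
\end{proof}

Our last result shows that the dimension hypothesis in Theorem \ref{thm_arbitrary} is sharp in equal characteristic zero.

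\begin{theorem}
\label{thm_dimtwo}
Let $R$ be an excellent Henselian local ring of dimension at most two that contains $\QQ$. For every system $f$ over $R$ there is an $m\ge1$ such that $\beta_f(c)\le F_2^{\circ m}(c)$ for all $c$.
\end{theorem}

The proof combines resolution of singularities with two lemmas. In both of them, $\kk$ has characteristic zero, $S=\kk[\![t,x]\!]$ and $\nn=(t,x)$. The first lemma extracts an approximate greatest common divisor.

\begin{lemma}
\label{lem_gcd}
Let $e,\theta\ge1$ be integers, and let $g$ be a vector over $S$ with some entry outside $\nn^e$. Then there are $\pi\in S\setminus\nn^e$, a vector $z$ over $S$ and an integer $1\le M\le\theta^{e-1}$ such that
\[
g\equiv\pi z\pmod{\nn^{\theta M}}\qquad\text{and}\qquad\nn^{e^2M}\subseteq(z).
\]
\end{lemma}

\begin{proof}
For a vector $z$, let $o(z)$ be the least $x$-adic order of an entry of $z$ modulo $t$. After a linear change of $t,x$, we have $o(g)<e$. Choose $i\in\{0,\ldots,e\}$ maximal such that $g\equiv\pi z$ modulo $t^{\theta^{e-i}}$, for some vector $z$ and some distinguished polynomial $\pi\in\kk[\![t]\!][x]$ of degree at least $i$. The value $i=0$ is admissible, with $\pi=1$. Since $\deg\pi+o(z)=o(g)<e$, we have $i<e$, $\pi\notin\nn^e$ and $o(z)<e$. Put $M=\theta^{e-i-1}$. By maximality of $i$,
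\begin{equation}
\label{eq_nofactor}
(z)\not\subseteq(W,t^M)\quad\text{for every distinguished polynomial $W$ of positive degree.}
\end{equation}

By Weierstrass preparation, $(z)$ contains a distinguished polynomial $W_0$ of degree less than $e$. Suppose that $t^bW\in(z)$, with $W$ distinguished of positive degree. By \eqref{eq_nofactor}, the remainder of some entry of $z$ upon division by $W$ is not divisible by $t^M$. So this remainder is a unit times $t^{b'}W'$, where $b'<M$ and $W'$ is distinguished with $\deg W'<\deg W$. It follows that $t^{b+b'}W'\in(z)$. Starting from $W_0$, we reach degree zero in fewer than $e$ steps. Hence $t^{eM}\in(z)$. Thus $S/(z)$ is a quotient of $S/(t^{eM},W_0)$ and has length at most $e^2M$.
\end{proof}

The second lemma is a quantitative form of the well-known fact that a section of a morphism of regular schemes lies in the smooth locus.

\begin{lemma}
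\label{lem_regular}
Let $\fb,\fz$ be ideals of $S[y_1,\ldots,y_s]$ such that $\Spec(S[y]/\fb)$ is regular outside $V(\fz)$. Then there is $C\ge1$ with the following property. If $h\ge1$ and $p\in S^s$ satisfy $\nn^h\subseteq\fz(p)$ and $\fb(p)\subseteq\nn^{6Ch}$, then $\fb$ has a zero congruent to $p$ modulo $\nn^h$.
\end{lemma}

\begin{proof}
Let $\fb=(G_1,\ldots,G_q)$, and let $H$ be the ideal \eqref{eq_Elkik}. Define $H^+$ in the same way, after adding the columns $\partial G_i/\partial t$ and $\partial G_i/\partial x$ to the Jacobian matrix.

Let $\qq$ be a prime of $S[y]$ and $\qq_0=\qq\cap S$. The Jacobian criterion in characteristic zero \cite[\S30]{Mat86} applies to $\qq_0\subseteq S$, and to the image of $\qq$ in the polynomial ring over the residue field of $\qq_0$. Together, these show that the enlarged Jacobian matrix of generators of $\qq$ has rank $\Ht\qq$ modulo $\qq$. So the members of a regular system of parameters of $S[y]_\qq$ have linearly independent gradients modulo $\qq$. If $\qq\supseteq\fb$ and $\qq\not\supseteq\fz$, then $\fb S[y]_\qq$ is generated by some of the $G_i$ that form part of a regular system of parameters. Hence $H^+\not\subseteq\qq$. It follows that $\fz^C\subseteq H^++\fb$ for some $C\ge1$.

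Put $N=Ch$. Differentiate the relations $G_i(p)\in\nn^{6N}$ with respect to $t$ and $x$. We find that at $p$, modulo $\nn^{6N-1}$, the two added columns are $S$-linear combinations of the others. Therefore
\[
\nn^N\subseteq\fz(p)^C\subseteq H^+(p)+\fb(p)\subseteq H(p)+\nn^{6N-1},
\]
and $\nn^N\subseteq H(p)$ by Nakayama's lemma.

Now $\fb(p)\subseteq(t^{3N},x^{3N})$. Lemma \ref{lem_Elkik}, applied over $S/(t^{3N})$ with $\tau=x^N$, gives $p'\equiv p$ modulo $x^{2N}$ with $\fb(p')\subseteq(t^{3N})$. By Nakayama's lemma again, $\nn^N\subseteq H(p')$. Lemma \ref{lem_Elkik}, applied over $S$ with $\tau=t^N$, gives a zero of $\fb$ congruent to $p'$ modulo $t^{2N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dimtwo}]
By Cohen's structure theorem, $\widehat R$ is a finite algebra over $S=\kk[\![t,x]\!]$, where $\kk$ is the residue field of $R$. By Lemma \ref{lem_change}, we may assume that $R=S$. We prove the assertion for all ideals $\fa\subseteq S[y]$ by noetherian induction. It is trivial for the unit ideal.

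If $\fa$ is a proper ideal that is not prime, then $\fa_1\fa_2\subseteq\fa$ for two ideals $\fa_1,\fa_2\supsetneq\fa$. Since the $\nn$-adic order is a valuation, $\beta_\fa\le\beta_{\fa_1}+\beta_{\fa_2}$, and we are done by induction.

Let $\fa$ be prime. By Hironaka's theorem \cite[Main Theorem I]{Hi64}, there is a tuple $g=(g_1,\ldots,g_k)$ in $S[y]$ generating a nonzero ideal of $S[y]/\fa$ whose blow-up is regular. Present the Rees algebra of this ideal as $S[y,z_1,\ldots,z_k]/\fb$. Then $\fa\subseteq\fb$. The ideal $\fb$ is generated by finitely many polynomials $G_i(y,z)$, homogeneous in $z$ of degrees $d_i$, with $G_i(y,g(y))\in\fa$. Fix $d\ge1$ with $d\ge d_i$ for all $i$. Outside $V(z)$, the spectrum of the Rees algebra is a $\mathbb G_m$-bundle over the blow-up, so it is regular. Let $C$ be the constant of Lemma \ref{lem_regular} for $\fb$ and $\fz=(z)$.

The ideal $\fa'=\fa+(g)$ strictly contains $\fa$. Given $c$, put
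\[
e=\max\{1,c,\beta_{\fa'}(c)\},\qquad\theta=(6C+d)e^2.
\]
We claim that $\beta_\fa(c)\le\theta^e$, which finishes the induction.

Let $\bar y$ satisfy $\fa(\bar y)\subseteq\nn^{\theta^e}$. If $g(\bar y)\in\nn^e$, then $\fa'(\bar y)\subseteq\nn^e$, and $\bar y$ is congruent modulo $\nn^c$ to a zero of $\fa'$. Otherwise, Lemma \ref{lem_gcd} provides $\pi\notin\nn^e$, a vector $\bar z$ and $1\le M\le\theta^{e-1}$ with
\[
g(\bar y)\equiv\pi\bar z\pmod{\nn^{\theta M}},\qquad\nn^h\subseteq(\bar z),\quad\text{where } h=e^2M.
\]
As $\theta M\le\theta^e$, we obtain
\[
\pi^{d_i}G_i(\bar y,\bar z)=G_i(\bar y,\pi\bar z)\equiv G_i(\bar y,g(\bar y))\equiv0\pmod{\nn^{\theta M}}.
\]
So $G_i(\bar y,\bar z)$ has order at least $\theta M-de\ge6Ch$. By Lemma \ref{lem_regular}, $\fb$ has a zero congruent to $(\bar y,\bar z)$ modulo $\nn^h\subseteq\nn^c$. Its $y$-component is the required zero of $\fa$.
\end{proof}

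Theorem \ref{thm_dimtwo} does not determine the true order of growth in dimension two, and its proof needs characteristic zero. We were not able to settle the following.

\begin{question}
Let $R$ be a complete noetherian local ring of dimension two. Is every Artin function over $R$ bounded by a polynomial?
\end{question}

\begin{thebibliography}{BDLD79}

\bibitem[Art69]{A69} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem[BDLD79]{BDLD79} J.~Becker, J.~Denef, L.~Lipshitz and L.~van den Dries, \emph{Ultraproducts and approximation in local rings I}, Invent. Math. \textbf{51} (1979), 189--203.

\bibitem[Dua22]{Du22} L.~Duarte, \emph{Betti numbers under small perturbations}, J. Algebra \textbf{594} (2022), 138--153.

\bibitem[DNQ24]{DNQ} N.~H.~Duc, H.~D.~Nguyen and P.~H.~Quy, \emph{On the perturbations of Noetherian local domains}, arXiv:2411.19011.

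\bibitem[Elk73]{El73} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

\bibitem[Gre66]{Gr66} M.~J.~Greenberg, \emph{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES \textbf{31} (1966), 59--64.

\bibitem[Hir64]{Hi64} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. (2) \textbf{79} (1964), 109--326.

\bibitem[JL89]{JL89} C.~U.~Jensen and H.~Lenzing, \emph{Model theoretic algebra}, Gordon and Breach, New York, 1989.

\bibitem[Las78]{La78} D.~Lascar, \emph{Caract\`ere effectif des th\'eor\`emes d'approximation d'Artin}, C. R. Acad. Sci. Paris S\'er. A \textbf{287} (1978), 907--910.

\bibitem[Mat86]{Mat86} H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[PP75]{PP75} G.~Pfister and D.~Popescu, \emph{Die strenge Approximationseigenschaft lokaler Ringe}, Invent. Math. \textbf{30} (1975), 145--174.

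\bibitem[Pop86]{Po86} D.~Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.

\bibitem[QT23]{QT23} P.~H.~Quy and N.~V.~Trung, \emph{When does a perturbation of the equations preserve the normal cone?}, Trans. Amer. Math. Soc. \textbf{376} (2023), 4957--4978.

\bibitem[Ron05]{Ro05} G.~Rond, \emph{Sur la lin\'earit\'e de la fonction de Artin}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 979--988.

\bibitem[Ron06]{Ro06} G.~Rond, \emph{Lemme d'Artin--Rees, th\'eor\`eme d'Izumi et fonction de Artin}, J. Algebra \textbf{299} (2006), 245--275.

\bibitem[Ron10]{Ro10} G.~Rond, \emph{Bornes effectives des fonctions d'approximation des solutions formelles d'\'equations binomiales}, J. Algebra \textbf{323} (2010), 2547--2555.

\bibitem[Ron13]{Ro13} G.~Rond, \emph{\L ojasiewicz inequality over the ring of power series in two variables}, Math. Res. Lett. \textbf{20} (2013).

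\bibitem[Ron18]{Ro18} G.~Rond, \emph{Artin approximation}, J. Singul. \textbf{17} (2018), 108--192.

\bibitem[Ros84]{Rose} H.~E.~Rose, \emph{Subrecursion: functions and hierarchies}, Oxford University Press, 1984.

\bibitem[Spi90]{Sp90} M.~Spivakovsky, \emph{Valuations, the linear Artin approximation theorem and convergence of formal functions}, Proceedings of the II SBWAG, \'Alxebra \textbf{54}, Santiago de Compostela, 1990, 237--254.

\bibitem[Tan26]{Tan26} T.~T.~Q.~Tan, \emph{An improved upper bound for the perturbation index}, arXiv:2609.05299.

\end{thebibliography}

\end{document}
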